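\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,lmodern,algorithm,algpseudocode,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\Inf}{\mathbb{I}}
\newcommand{\zero}{\vec{0}}
\newcommand{\one}{\vec{1}}
\newcommand{\vx}{\vec{x}}
\newcommand{\vy}{\vec{y}}
\newcommand{\vz}{\vec{z}}
\newcommand{\va}{\vec{a}}
\newcommand{\vb}{\vec{b}}
\newcommand{\vc}{\vec{c}}
\newcommand{\vd}{\vec{d}}
\newcommand{\vo}{\vec{o}}
\newcommand{\vp}{\vec{p}}
\newcommand{\vs}{\vec{s}}
\newcommand{\vl}{\vec{\ell}}
\newcommand{\rd}[1]{\lfloor #1 \rfloor_{*}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
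\allowdisplaybreaks

\begin{document}

\title{Parallel Protocols for Combinatorial Auctions\\ with XOS and Subadditive Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many rounds of simultaneous polynomial-length messages are needed to approximate the optimal welfare of a combinatorial auction with $m$ items within a constant factor. For XOS bidders and any fixed $\eps>0$, we obtain a $1-1/e-\eps$ fraction of the optimum in $O(\log m/\log\log m)$ rounds. The fraction and the number of rounds both match known lower bounds. For subadditive bidders, we show that every constant factor requires $m^{\Omega(1)}$ rounds. More precisely, with $m$ to $\mathrm{poly}(m)$ subadditive bidders and $\Omega(\log^3 m)\le r\le m$ rounds, the best approximation factor is $\Theta(\sqrt{\log m/\log r})$. Earlier protocols with polylogarithmically many rounds guarantee only a polylogarithmic factor for either class, and earlier lower bounds do not apply beyond $O(\log m/\log\log m)$ rounds.
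\end{abstract}

\section{Introduction}

The subject of this paper is welfare maximization in combinatorial auctions with few rounds of communication. There are $n$ bidders and $m$ items, each bidder has a private valuation for bundles of items, and the goal is an allocation of large total value. A valuation may have exponential size, so the bidders cannot simply disclose it. We consider two standard classes: subadditive valuations, and the subclass of XOS valuations, which are maxima of additive functions.

With polynomial communication and no limit on the number of rounds, the problem is well understood. Solving and rounding the configuration LP gives a $1-1/e$ fraction of the optimum for XOS bidders and a $1/2$ fraction for subadditive bidders~\cite{DS06,Feige09}. Improving either constant requires exponential communication~\cite{DNS10,EFNTW19}.

These algorithms consult the bidders polynomially many times in sequence. Dobzinski, Nisan and Oren~\cite{DNO14} asked how much of this interaction is necessary when all bidders speak simultaneously in each round. They gave an $r$-round protocol with approximation factor $\widetilde O(r\, m^{1/(r+1)})$, so that $O(\log m)$ rounds give a polylogarithmic factor. Following the work~\cite{ANRW15} on matchings, Assadi~\cite{Assadi17} proved that a constant factor needs $\Omega(\log m/\log\log m)$ rounds, even for XOS bidders. As far as we know, constant factors in polylogarithmically many rounds were known only in special cases. These include a bounded number of bidders (see~\cite{BMW18} for two) and submodular valuations, to which the parallel algorithms for a matroid constraint apply~\cite{BRS19,CQ19,ENV19}. For XOS and subadditive bidders, the number of rounds needed for a constant factor was only known to lie between $\Omega(\log m/\log\log m)$ and a polynomial.

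We close this gap for both classes, and the two answers lie at its opposite ends. For XOS bidders, Assadi's bound is tight, even if we insist on the optimal ratio.

\begin{theorem}
\label{thm:xos}
For every $\eps>0$, there is a protocol for XOS bidders with the following properties:
\begin{itemize}
\item It is deterministic, and every message has $\mathrm{poly}(n,m,1/\eps)$ bits;
\item Its allocation has welfare at least $(1-1/e-\eps)\OPT$;
\item It uses $O\left(\frac{\log m}{\eps^5\log\log m}\right)$ rounds, for any number of bidders.
\end{itemize}
\end{theorem}

For subadditive bidders, we give matching upper and lower bounds on the approximation factor.

\begin{theorem}
\label{thm:sub}
For every $r\ge 20\ln^3(nm)$, there is a protocol for subadditive bidders with the following properties:
\begin{itemize}
\item It uses at most $r$ rounds, and every message has $\mathrm{poly}(n,m)$ bits;
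\item Its approximation factor, in expectation, is $O\left(1+\sqrt{\log(nm)/\log r}\right)$.
\end{itemize}
\end{theorem}

\begin{theorem}
\label{thm:lb}
Every randomized $r$-round protocol for $n\ge m$ subadditive bidders whose messages have $\Lambda$ bits has approximation factor
\[ \Omega\left(\sqrt{\frac{\log m}{\log\left(r\log(\Lambda m)\right)}}\right). \]
\end{theorem}

In particular, with $m$ to $\mathrm{poly}(m)$ bidders and polynomial communication, a sufficiently large constant factor $\alpha$ takes $m^{\Theta(1/\alpha^2)}$ rounds. With $\log^C m$ rounds for a constant $C>3$, the best factor is $\Theta(\sqrt{\log m/\log\log m})$. These results concern communication only. We do not bound local computation, and we do not address incentives.

\medskip
{\bf Origin of the techniques.} Our protocols build on the parallel algorithm of Ene and Nguy\~{\^{e}}n~\cite{EN19} for DR-submodular maximization. That algorithm works in phases and keeps two coupled vectors. The vector $\vz$ rises on all eligible coordinates at once, so no coordinate stays eligible for long. The vector $\vx$ follows only where the step is profitable, as judged at the point where the step ends. The first vector controls the number of rounds and the second controls the value. We give such a pair to every bidder, indexed by items instead of the exponentially many bundles. As a result, a bidder is rarely held back on any particular item of its optimal bundle. For an XOS valuation, losing each item rarely costs little. For a subadditive valuation it can cost almost everything, and Theorems~\ref{thm:sub} and~\ref{thm:lb} measure this cost.

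We also use several other known ideas. The XOS protocol uses continuous greedy~\cite{Vondrak08}, entropic projections~\cite{HW01}, a margin for accepting new items~\cite{CK15}, and logarithmic growth factors to save a $\log\log$ factor in rounds~\cite{BCS16}. The subadditive protocol uses exponential prices with slowly growing demands~\cite{LN93,Young01,AKR07} and proportional sharing~\cite{Kelly97}. Its analysis passes to sparse subsets of the optimal bundles, as in~\cite{DKL20}. The lower bound combines pointer chasing~\cite{NW93}, round elimination in the style of~\cite{ANRW15,Assadi17}, and valuations defined by set covers~\cite{BR11,EFNTW19}.

\section{Preliminaries}

Bidder $i\in[n]$ has a monotone valuation $v_i:2^{[m]}\to\R_+$ with $v_i(\emptyset)=0$, and each value can be written with polynomially many bits. A valuation is \emph{subadditive} if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. It is \emph{XOS} if $v(S)=\max_{\va}\sum_{j\in S}a_j$, where $\va$ ranges over a finite set of non-negative vectors called \emph{clauses}. An allocation consists of disjoint bundles $S_1,\dots,S_n$, and its welfare is $\sum_i v_i(S_i)$. We let $\OPT$ be the maximum welfare and $M=\max_{i,j}v_i(\{j\})$. Subadditivity gives $v_i(S)\le|S|M$, so $M\le\OPT\le mM$. We assume that $M>0$ and $m\ge3$.

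In each \emph{round}, all bidders simultaneously write a message on a public board. A message depends on the valuation of its sender and on the earlier rounds. The allocation is computed from the board. A protocol has \emph{approximation factor} $\alpha$ if its expected welfare is at least $\OPT/\alpha$ on every instance. Both of our protocols spend their first round announcing $\max_j v_i(\{j\})$, which makes $M$ public.

\medskip
{\bf Basic notation.} Inequalities between vectors, the product $\circ$ and the minimum $\wedge$ are coordinate-wise. The indicator vector of $S$ is $\one_S$, and $c(S)=\ip{\vc}{\one_S}$. For a vector $\vx_i$ that belongs to bidder $i$, we write $x_{iu}$ for its coordinate $u$.

A \emph{fractional allocation} gives each bidder a distribution $\mu_i$ over bundles such that $\sum_i\Pr_{S\sim\mu_i}[j\in S]\le1$ for every item $j$. Its value is $\sum_i\E_{S\sim\mu_i}v_i(S)$, which is at most $mM$. The proof of Theorem~\ref{thm:sub} relies on the following rounding theorem.

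\begin{lemma}[Feige~\cite{Feige09}]
\label{lem:feige}
There is a randomized procedure that takes a fractional allocation, has no access to the valuations, and returns an allocation. If the valuations are subadditive, the expected welfare is at least half of the value of the fractional allocation.
\end{lemma}

\section{The algorithms}
\label{sec:algo}

\subsection{XOS bidders}

We assume that $1/\eps\ge10$ is an integer and prove a guarantee of $(1-1/e)(1-9\eps)$. Rescaling $\eps$ then gives Theorem~\ref{thm:xos}. The protocol is Algorithm~\ref{alg:xos}, with parameters
\[ L=2\ln m,\qquad T=\left\lceil\frac{L}{\eps^2\ln L}\right\rceil,\qquad C=\frac{3}{\eps^2},\qquad \delta=\frac{\eps}{C}. \]

{\bf From clauses to sets.} Let $\lambda_q=(1-\eps)^qM$ and $Q=\lceil\ln(m/\eps)/\eps\rceil$, so that $\lambda_Q\le\eps M/m$. The universe $U$ consists of the \emph{elements} $(j,q)$ with $j\in[m]$ and $0\le q<Q$. Element $(j,q)$ has weight $w_{(j,q)}=\lambda_q-\lambda_{q+1}$, and thus $w(U)\le mM$. A clause $\va$ \emph{covers} $(j,q)$ if $a_j\ge\lambda_q$. Let $\mathcal F_i$ be the family of all subsets of $U$ that are covered by a single clause of $v_i$. Let $K_i$ be the convex hull of their indicator vectors. This polytope is down-closed.

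\medskip
{\bf Local operations.} Each phase has a public positive weight vector $\vc$. We define
\[ V_i(\vx)=\max\{\ip{\vc}{\vy}: \vy\in K_i,\ \vy\le\vx\}. \]
Let $U_i$ be the union of the sets in $\mathcal F_i$. For $\va\ge\zero$ and $\vb$ positive on $U_i$, let
\[ D_i(\va,\vb)=\sum_{u\in U_i}c_u\left(a_u\ln\frac{a_u}{b_u}-a_u+b_u\right)\ge0,\qquad \Proj_i(\vb)=\arg\min_{\va\in K_i}D_i(\va,\vb). \]
Finally, $\rd{\vx}$ is $\vx$ with each coordinate rounded down to a multiple of $\eps/(nm)$. Rounding the vectors of all bidders lowers their sum by at most $\eps/m$ in each coordinate.

\medskip
{\bf The two vectors.} The \emph{request} $\vz_i$ is multiplied by $L$ wherever it constrains bidder $i$. The \emph{holdings} $\vx_i$ receive only the part of the request that is worth a small fee.

\begin{algorithm}[t]
\caption{Protocol for XOS bidders. Lines that mention $i$ are executed by all bidders at once.}
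\label{alg:xos}
\begin{algorithmic}[1]
\State $\vl\gets\zero$, \ $\vs_i\gets\zero$
\For{each of $1/\delta$ phases}
  \State $c_u\gets w_u\exp(-\ell_u)$ for all $u\in U$
  \State $\vx_i\gets\zero$, \ $\vz_i\gets\Proj_i(m^{-2}\one)$
  \For{$t=1$ to $T$}
    \State Write $\rd{\vx_i}$ and $\rd{\vz_i}$ on the board \label{line:write}
    \State $A\gets\{u: \text{coordinate $u$ of both } \sum_i\rd{\vx_i}\text{ and }\sum_i\rd{\vz_i}\text{ is at most }1/\eps^2\}$
    \State Let $\vd_i$ maximize $V_i(\vx_i+\vd)-\eps\ip{\vc}{\vd}$ subject to $\zero\le\vd\le\vz_i\circ\one_A$ \label{line:d}
    \State $W_i\gets\{u\in A: d_{iu}=z_{iu}\}$
    \State $\vx_i\gets\vx_i+\vd_i$
    \State $\vz_i\gets\Proj_i\big(\vz_i+(L-1)\,\vz_i\circ\one_{W_i}\big)$ \label{line:z}
  \EndFor
  \State Choose $\vy_i\in K_i$ with $\vy_i\le\vx_i$ and $\ip{\vc}{\vy_i}=V_i(\vx_i)$, and write $\rd{\vy_i}$ \label{line:y}
  \State Consider the profile $(\rd{\vy_i})_i$ and the $T$ profiles $(\rd{\vz_i})_i$ written in this phase
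  \State Among these, let $(\va_i)_i$ maximize $\ip{\vc}{C\one\wedge\sum_i\va_i}$ \label{line:best}
  \State $\vl\gets\vl+\delta\,(C\one\wedge\sum_i\va_i)$, \ $\vs_i\gets\vs_i+\delta\va_i$
\EndFor
\State Write at most $|U|+1$ sets of $\mathcal F_i$ whose indicator vectors have $\vs_i$ in their convex hull \label{line:lists}
\State Choose one listed set $E_i$ for each bidder so as to maximize $w(\bigcup_iE_i)$
\State Give item $j$ to a bidder whose set contains $(j,q)$ with the least $q$, if there is one
\end{algorithmic}
\end{algorithm}

Every $\va_i$ lies in $K_i$, and the final $\vs_i$ is their average. Hence the list on line~\ref{line:lists} exists by Carath\'eodory's theorem.

\subsection{Subadditive bidders}

In this protocol, the parameters are
\[ L=\ln(nm),\quad T=r-2,\quad \beta=\frac{6L^2}{T},\quad k=\left\lceil\sqrt{\frac{L}{\ln(1/\beta)}}\right\rceil,\quad B=\beta^{-k},\quad T'=\lfloor\log_B(nm^2)\rfloor+1. \]
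Since $r\ge20L^3$, we have $T\ge18L^3$ and $1/\beta\ge r^{1/3}\ge2$.

\medskip
{\bf Capped demand.} Given prices $\vp\ge\zero$ and caps $\vz>\zero$, the \emph{capped demand} of bidder $i$ is a distribution $\mu$ over bundles that maximizes the utility $\E_{S\sim\mu}[v_i(S)-p(S)]$ subject to $\vx\le\vz$, where $x_j=\Pr_{S\sim\mu}[j\in S]$. Item $j$ is \emph{tight} if $x_j=z_j$.

\medskip
{\bf Two auctions.} Algorithms~\ref{alg:slow} and~\ref{alg:fast} both raise the caps of tight items. In the slow auction the prices are low, and each item is tight for a given bidder in at most a $\beta$ fraction of the rounds. In the fast auction the prices are about $B$ times higher, and each item is tight for a given bidder fewer than $T'$ times.

\begin{algorithm}[t]
\caption{The slow auction with price budget $P$. Here $\kappa=(\ln m)/T$ and $\eta=1/(10\ln m)$.}
\label{alg:slow}
\begin{algorithmic}[1]
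\State $\vl\gets\zero$, \ $\vz_i\gets\frac1n\one$
\For{$t=1$ to $T$}
  \State $p_j\gets P\exp(\kappa\ell_j)/\sum_{j'}\exp(\kappa\ell_{j'})$ for all $j$
  \State Compute the capped demand $\mu_i^t$ for $(\vp,\vz_i)$, with marginals $\vx_i$ and tight set $W_i^t$
  \State Write $\lceil nx_{ij}\rceil$ for all $j$
  \State $\ell_j\gets\ell_j+\frac1n\sum_i\lceil nx_{ij}\rceil$ for all $j$
  \State $z_{ij}\gets(1+\eta)z_{ij}$ for all $j\in W_i^t$
  \State {\bf if} $\|\vl\|_\infty>5T$ {\bf then} leave the loop
\EndFor
\State The candidate is $\mu_i=\frac1{6T}\sum_t\mu_i^t$, with the remaining probability on $\emptyset$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{The fast auction.}
\label{alg:fast}
\begin{algorithmic}[1]
\State $b_{ij}\gets M/(nm)$ for all $i,j$
\For{$t=1$ to $T'$}
  \State $p_j\gets\sum_ib_{ij}$ and $z_{ij}\gets b_{ij}/p_j$ for all $i,j$
  \State Compute the capped demand $\mu_i^t$ for $(B\vp,\vz_i)$ and write its tight set
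  \State $b_{ij}\gets Bb_{ij}$ for every item $j$ that is tight for $i$
\EndFor
\State The candidates are the $T'$ profiles $(\mu_i^t)_i$
\end{algorithmic}
\end{algorithm}

The protocol runs the fast auction in parallel with one slow auction for each $P=2^qM$, $0\le q\le\lceil\log_2(12m)\rceil$. We add one more candidate, which allocates a single item at value $M$. In the last round, the bidders describe all the candidates on the board (see Section~\ref{sec:count}). The best candidate is then rounded using Lemma~\ref{lem:feige}.

\section{Analysis of the approximation guarantee}

\subsection{XOS bidders}

Fix an optimal allocation and, for each bidder, a clause that attains the value of its bundle. Let $O_i\in\mathcal F_i$ be the set of elements $(j,q)$ such that $j$ is in the bundle of $i$ and this clause covers $(j,q)$. The sets $O_i$ are disjoint, and at most $m$ of them are non-empty. Let $O=\bigcup_iO_i$. The elements of item $j$ that a clause $\va$ covers have total weight between $(1-\eps)a_j-\lambda_Q$ and $a_j$. Therefore
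\begin{equation}
\label{eq:wO}
(1-2\eps)\OPT\le w(O)\le\OPT.
\end{equation}

We first analyze a single phase. A superscript $t$ refers to iteration $t$. In particular, $\vz_i^t$ is the request written in that iteration, and $\vx_i^t$ is the holdings after it. Let $V_i=V_i(\vx_i^T)$ and $V=\sum_iV_i$, and let $G$ be the maximum on line~\ref{line:best}. Since $\vc\le\vec w$, we have $c(O)\le\OPT$ and $c(U)\le mM$.

\begin{lemma}
\label{lem:holdings}
The holdings have the following properties:
\begin{itemize}
\item[(1)] $\sum_i\vx_i^T\le C\one$;
\item[(2)] $\ip{\vc}{\vx_i^T}=\sum_t\ip{\vc}{\vd_i^t}\le V_i/\eps$;
\item[(3)] $(1-\eps)\,c(E)\le V_i$ for every $t$ and every $E\in\mathcal F_i$ with $E\subseteq A^t\setminus W_i^t$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The holdings of an element grow only when the element is in $A^t$. At that point, the total holdings and the total request for it are each at most $1/\eps^2+1$. Thus the new total is at most $2/\eps^2+2\le C$.

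(2) Since $\vd=\zero$ is feasible on line~\ref{line:d}, we have $\eps\ip{\vc}{\vd_i^t}\le V_i(\vx_i^t)-V_i(\vx_i^{t-1})$. Summing over $t$ gives the claim.

(3) Let $\vy\in K_i$ attain $V_i(\vx_i^t)$. We have $d_{iu}^t<z_{iu}^t$ for all $u\in E$, so $\vd_i^t+\theta\one_E$ is feasible on line~\ref{line:d} for small $\theta>0$. Hence
\[ \eps\theta\,c(E)\overset{(a)}{\ge}V_i(\vx_i^t+\theta\one_E)-V_i(\vx_i^t)\overset{(b)}{\ge}\theta\big(c(E)-V_i(\vx_i^t)\big). \]
Step (a) is the optimality of $\vd_i^t$. Step (b) holds because $(1-\theta)\vy+\theta\one_E$ lies in $K_i$ and is at most $\vx_i^t+\theta\one_E$. The claim follows, since $V_i(\vx_i^t)\le V_i$.
\end{proof}

The next lemma shows that the requests rarely constrain the optimal solution. It uses the standard fact that $\Proj_i(\vb)$ is positive on $U_i$ and that $D_i(\vo,\Proj_i(\vb))\le D_i(\vo,\vb)$ for all $\vo\in K_i$. We include the proof as Lemma~\ref{lem:proj} in the appendix.

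\begin{lemma}
\label{lem:tight}
There is an iteration $t$ with $\sum_ic(O_i\cap W_i^t)\le\eps V+2\eps^2\OPT$.
\end{lemma}
\begin{proof}
Fix $i$ with $O_i\ne\emptyset$, and let $\Delta^t=D_i(\one_{O_i},\vz_i^t)$. The initial projection gives
\[ \Delta^1\le D_i(\one_{O_i},m^{-2}\one)\le L\,c(O_i)+M/m. \]
For every iteration, we have
\begin{align*}
\Delta^{t+1}-\Delta^t
&\overset{(a)}{\le}-\ln L\cdot c(O_i\cap W_i^t)+(L-1)\ip{\vc}{\vz_i^t\circ\one_{W_i^t}}\\
&\overset{(b)}{\le}-\ln L\cdot c(O_i\cap W_i^t)+L\ip{\vc}{\vd_i^t}.
\end{align*}
The right-hand side of (a) is the exact change caused by the multiplication on line~\ref{line:z}, and the projection can only decrease the divergence. Step (b) holds because $\vd_i^t$ and $\vz_i^t$ agree on $W_i^t$.

We sum over $t$, using $\Delta^{T+1}\ge0$ and Lemma~\ref{lem:holdings}(2). We then sum over the at most $m$ bidders with $O_i\neq\emptyset$, and obtain
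\[ \ln L\sum_t\sum_ic(O_i\cap W_i^t)\le L\,c(O)+M+LV/\eps\le 2L\cdot\OPT+LV/\eps. \]
Dividing by $T\ln L\ge L/\eps^2$ proves the bound for the average iteration.
\end{proof}

\begin{lemma}
\label{lem:phase}
We have $G\ge c(O)-6\eps\OPT$.
\end{lemma}
\begin{proof}
Take the iteration $t$ of Lemma~\ref{lem:tight}. By Lemma~\ref{lem:holdings}(2), the elements whose total holdings exceed $1/\eps^2$ have $c$-weight at most $\eps V$. The profile $(\rd{\vz_i^t})_i$ competes on line~\ref{line:best} and $C\ge1/\eps^2$. Hence the elements whose total written request exceeds $1/\eps^2$ have $c$-weight at most $\eps^2G$. Together, $c(U\setminus A^t)\le\eps V+\eps^2G$. Therefore
\begin{align*}
c(O)&\le c(U\setminus A^t)+\sum_ic(O_i\cap W_i^t)+\sum_ic\big((O_i\cap A^t)\setminus W_i^t\big)\\
&\overset{(a)}{\le}(\eps V+\eps^2G)+(\eps V+2\eps^2\OPT)+\frac{V}{1-\eps}\\
&\overset{(b)}{\le}(1+4\eps)G+2\eps\OPT.
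\end{align*}
Step (a) uses Lemma~\ref{lem:tight} and Lemma~\ref{lem:holdings}(3).

For (b), Lemma~\ref{lem:holdings}(1) gives $\sum_i\rd{\vy_i}\le C\one$. Hence $G\ge V-(\eps/m)\,c(U)\ge V-\eps\OPT$. We also used $\eps\le1/10$, which gives $2\eps+1/(1-\eps)\le1+3.2\eps$.

The lemma follows by rearranging and using $c(O)\le\OPT$.
\end{proof}

We now add up the gains of the phases.

\begin{theorem}
\label{thm:xos-approx}
The allocation of Algorithm~\ref{alg:xos} has welfare at least $(1-1/e)(1-9\eps)\OPT$.
\end{theorem}
\begin{proof}
Let $F(\vl)=\sum_uw_u(1-\exp(-\ell_u))$. Consider a phase that changes $\vl$ to $\vl'$. We have
\[ F(\vl')-F(\vl)\overset{(a)}{\ge}(1-\eps)\delta G\overset{(b)}{\ge}\delta\big(c(O)-7\eps\OPT\big)\overset{(c)}{\ge}\delta\big(w(O)-7\eps\OPT-F(\vl)\big). \]
Step (a) holds because each coordinate grows by some $\theta\le\delta C=\eps$, and $1-\exp(-\theta)\ge(1-\eps)\theta$. Step (b) is Lemma~\ref{lem:phase} together with $c(O)\le\OPT$. Step (c) follows from $w(O)-c(O)\le F(\vl)$.

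Thus each phase replaces the gap $w(O)-7\eps\OPT-F(\vl)$ by at most $1-\delta$ times that gap. By~\eqref{eq:wO}, the final vector satisfies $F(\vl)\ge(1-1/e)(1-9\eps)\OPT$.

Suppose that each bidder independently draws a set from its list with marginals $\vs_i$. Since $\sum_i\vs_i\ge\vl$, element $u$ is in the union with probability $1-\prod_i(1-s_{iu})\ge1-\exp(-\ell_u)$. Hence the best choice of sets has $w(\bigcup_iE_i)\ge F(\vl)$.

Finally, suppose that item $j$ goes to bidder $i$ on account of the element $(j,q)$. The elements of item $j$ in the union have total weight at most $\lambda_q$. The clause that covers $E_i$ has $a_j\ge\lambda_q$. Therefore the welfare is at least $w(\bigcup_iE_i)$.
\end{proof}

\subsection{Subadditive bidders}

The following lemma is the counterpart of Lemma~\ref{lem:holdings}(3).

\begin{lemma}
\label{lem:demand}
Let $\mu$ be a capped demand of bidder $i$ for $(\vp,\vz)$, with marginals $\vx$, utility $\gamma$ and tight set $W$. Then $\gamma$ and $\ip{\vp}{\vx}$ are both at most $\E_{S\sim\mu}v_i(S)$. Moreover, $v_i(S)\le\gamma+p(S)$ for every bundle $S$ that is disjoint from $W$.
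\end{lemma}
\begin{proof}
The empty bundle is feasible, so $\gamma\ge0$. The first claim follows from $\gamma+\ip{\vp}{\vx}=\E_{S\sim\mu}v_i(S)$. For the second, the mixture that picks $S$ with a small probability and otherwise follows $\mu$ respects the caps. By optimality of $\mu$, we get $v_i(S)-p(S)\le\gamma$.
\end{proof}

Let $\ALG$ be the largest value of a candidate. In either auction, let $\gamma_i^t$ be the utility of bidder $i$ in round $t$, and let $\val_t=\sum_i\E_{S\sim\mu_i^t}v_i(S)$.

\begin{lemma}
\label{lem:slow}
The candidate of every slow auction is a fractional allocation. If $P>6\ALG$, then the auction runs for all $T$ rounds, and:
\begin{itemize}
\item[(1)] $\frac1T\sum_t\sum_i\gamma_i^t\le6\ALG$;
\item[(2)] for all $i$ and $j$, we have $j\in W_i^t$ in at most $\beta T$ rounds.
\end{itemize}
\end{lemma}
\begin{proof}
When a cap $z_{ij}$ grows, it grows by $\eta x_{ij}$. Hence $\sum_iz_{ij}\le1+\eta\ell_j$ at the start of each round, and at that point $\ell_j\le5T$. Rounding up adds at most $1$ to the total demand. So the increase $D_j$ of $\ell_j$ in the round satisfies
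\[ D_j\le2+5\eta T,\qquad\text{and thus}\qquad D_j\le T\quad\text{and}\quad\kappa D_j\le\frac{2\ln m}{T}+\frac12\le1. \]
The final loads are therefore at most $6T$, and the candidate is a fractional allocation. Its value is $\sum_t\val_t/(6T)$.

Let $\Phi=\sum_j\exp(\k\ell_j)$, where $\k$ stands for $\kappa$. Since $\exp(\theta)\le1+2\theta$ on $[0,1]$, round $t$ multiplies $\Phi$ by at most $1+2\kappa\ip{\vp}{\vec D}/P$. By Lemma~\ref{lem:demand} and $\|\vp\|_1=P$, we have $\ip{\vp}{\vec D}\le\val_t+P$. Initially $\Phi=m$, so at all times
\[ \|\vl\|_\infty\le\frac{\ln\Phi}{\kappa}\le\frac{\ln m}{\kappa}+2T+\frac2P\sum_t\val_t\le3T+\frac{12T\cdot\ALG}{P}. \]
If $P>6\ALG$, this is less than $5T$, and the auction does not stop early.

Claim (1) follows from $\sum_i\gamma_i^t\le\val_t$. For (2), a tight item has cap at most $1$. Caps start at $1/n$, so the number of tight rounds is at most
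\[ 1+\frac{\ln n}{\ln(1+\eta)}\le1+20\ln m\ln n\le6L^2=\beta T.\qedhere \]
\end{proof}

\begin{lemma}
\label{lem:fast}
The candidates of the fast auction are fractional allocations. Let $\bar p_j=\sum_ib_{ij}$ at the end of that auction. Then $\sum_j\bar p_j\le(T'+1)\ALG$, and all bundles $R_1,\dots,R_n$ satisfy
\[ \sum_iv_i(R_i)\le T'\cdot\ALG+B\sum_i\bar p(R_i). \]
\end{lemma}
\begin{proof}
The caps of each item sum to $1$, which gives feasibility and $\val_t\le\ALG$. If $j$ is tight for $i$, the new bid is $Bb_{ij}=Bp_jx_{ij}$. By Lemma~\ref{lem:demand}, the new bids of bidder $i$ on its tight items sum to at most $\E_{S\sim\mu_i^t}v_i(S)$. This has two consequences.

First, the sum of all bids starts at $M\le\ALG$ and grows by at most $\ALG$ per round. This proves the bound on $\sum_j\bar p_j$.

Second, no bid ever exceeds $mM$. So each item is tight for each bidder at most $\log_B(nm^2)<T'$ times. We can therefore partition $R_i$ into sets $R_i^1,\dots,R_i^{T'}$ such that no item of $R_i^t$ is tight for $i$ in round $t$. Prices only increase, so subadditivity and Lemma~\ref{lem:demand} give $v_i(R_i)\le\sum_t\gamma_i^t+B\bar p(R_i)$. It remains to sum over $i$ and use $\sum_i\gamma_i^t\le\ALG$.
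\end{proof}

The slow auction accounts for all but a sparse part of the optimal allocation. That part is so sparse that the high prices of the fast auction are affordable on it.

\begin{theorem}
\label{thm:sub-approx}
We have $\OPT\le25k\cdot\ALG$.
\end{theorem}
\begin{proof}
Since $M\le\ALG\le mM$, one of the slow auctions has $6\ALG<P\le12\ALG$. Let $(S_i)_i$ be an optimal allocation. Choose rounds $t_1,\dots,t_k$ of this auction independently and uniformly at random, and let
\[ R_i=S_i\cap W_i^{t_1}\cap\dots\cap W_i^{t_k}. \]
By Lemma~\ref{lem:slow}(2), each item of $S_i$ is in $R_i$ with probability at most $\beta^k=1/B$. We have
\begin{align*}
\OPT&\overset{(a)}{\le}\sum_{h=1}^k\E\Big[\sum_iv_i(S_i\setminus W_i^{t_h})\Big]+\E\Big[\sum_iv_i(R_i)\Big]\\
&\overset{(b)}{\le}k(6\ALG+P)+T'\cdot\ALG+B\cdot\frac1B\sum_j\bar p_j\\
&\overset{(c)}{\le}(18k+2T'+1)\ALG.
\end{align*}
Step (a) holds because the valuations are monotone and subadditive.

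In (b), the first sum is bounded using Lemma~\ref{lem:demand} and Lemma~\ref{lem:slow}(1). Here the sets $S_i$ are disjoint and the prices of each round sum to $P$. The second sum is bounded using Lemma~\ref{lem:fast}.

Step (c) uses $P\le12\ALG$ and the bound on $\sum_j\bar p_j$.

Finally, $T'\le1+2L/(k\ln(1/\beta))\le1+2k$ by the choice of $k$, which completes the proof.
\end{proof}

\section{Analysis of the number of rounds}

\subsection{Rounds and message lengths of the protocols}
\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
The welfare guarantee is Theorem~\ref{thm:xos-approx}. After $M$ is announced, communication occurs only on lines~\ref{line:write}, \ref{line:y} and~\ref{line:lists}. The number of rounds is
\[ 2+\frac{T+1}{\delta}=O\left(\frac{\log m}{\eps^5\log\log m}\right). \]
Within a phase, a message consists of $O(|U|)$ multiples of $\eps/(nm)$, each at most $C$. The last message has $O(|U|^2)$ bits. Since $|U|=mQ$, all messages have polynomial length.
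\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We have $T'\le3L+1\le T$, so the protocol uses at most $T+2=r$ rounds. During the auctions, a bidder writes $O(m\log(n+1))$ bits per auction and round. All prices can be computed from the board.

In the last round, each bidder describes its distribution in each of the $O(L)$ candidates. By Carath\'eodory's theorem, it can reduce the support to $m+2$ bundles without changing the marginals or the value. It rounds the probabilities down to multiples of $1/(2nm(m+2))$, moving the excess to $\emptyset$. It then writes the bundles, their probabilities and their values. A bundle is worth at most $mM$, so each candidate loses at most $M/2\le\ALG/2$ in total.

By Lemma~\ref{lem:feige} and Theorem~\ref{thm:sub-approx}, the expected welfare is at least $\OPT/(100k)$. Since $1/\beta\ge r^{1/3}$, we have $k=O(1+\sqrt{L/\log r})$.
\end{proof}

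\subsection{A lower bound for subadditive bidders}
\label{sec:lb}

We now prove Theorem~\ref{thm:lb}. We first construct a game in which the players uncover a hidden structure only a few layers per round. The auction is a $k$-fold product of this game. The symbols $k$, $d$, $s$ and $T_i$ have new meanings in this section.

\medskip
{\bf The game.} There are $N$ players and $H$ layers. A \emph{tree} labels each string in $\{0,1\}^{h-1}$, for each $h\in[H]$, with an ordered pair $(a_0,a_1)$ of distinct elements of $[N+1]$. At layer $h$, a \emph{path} $\sigma\in\{0,1\}^H$ \emph{selects} the entry $a_{\sigma_h}$ of the label of $\sigma_1\dots\sigma_{h-1}$.

The input distribution $\mathcal D_H$ is as follows. Draw independent uniform permutations $\pi_1,\dots,\pi_H$ of $[N+1]$, and call $\pi_h(N+1)$ the \emph{trap} of layer $h$. For each player $i$, draw an independent uniform \emph{secret path} $s_i\in\{0,1\}^H$. In the tree of player $i$, the node of $s_i$ at layer $h$ is labeled with $\pi_h(i)$ and the trap, ordered so that $s_i$ selects $\pi_h(i)$. All other labels are independent and uniform. Each player sees only its own tree. The construction has two immediate properties:
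\begin{itemize}
\item[(P1)] In the tree of player $i$, every path other than $s_i$ selects a trap, namely in the first layer where it differs from $s_i$.
\item[(P2)] The tree of player $i$ has independent uniform labels and is independent of $s_i$.
\end{itemize}

\begin{lemma}
\label{lem:game}
Let $H\ge rd+1$. Consider a randomized $r$-round protocol on $\mathcal D_H$ whose messages have fixed lengths that sum to at most $\Lambda_0$ in each round. Let $\omega$ be its output. For every function $\phi$ with values in $[0,1]$,
\[ \E\,\phi(\omega,\pi_H)\le\max_{\omega'}\E_{\pi}\phi(\omega',\pi)+r\sqrt{\Lambda_0/2^d}, \]
where $\pi$ is a uniform permutation.
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=0$, the output is independent of $\pi_H$. Let $r\ge1$. By fixing the coins, we may assume that the protocol is deterministic.

Split the tree of player $i$ into its first $d$ layers $T_i$ and the subtrees $Y_i^\tau$, $\tau\in\{0,1\}^d$. Let $\tau_i$ be the first $d$ bits of $s_i$, and let $\Theta=(T_i,\tau_i)_{i\in[N]}$. Let $J$ consist of the trees $Y_i^{\tau_i}$, the remaining bits of the secret paths, and $\pi_{d+1},\dots,\pi_H$. Then $J$ has distribution $\mathcal D_{H-d}$ and is independent of $\Theta$. Given $(\Theta,J)$, all the other subtrees are independent and uniform.

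Let $\Pi=(\Pi_i)_i$ be the messages of the first round. Writing $\Ent$ for entropy and $\Inf$ for mutual information, we have
\begin{align*}
\Inf(\Theta,\Pi;J)=\Ent(\Pi\mid\Theta)-\Ent(\Pi\mid\Theta,J)
&\overset{(a)}{\le}\sum_i\Big(\Ent(\Pi_i\mid T_i,\tau_i)-\Ent(\Pi_i\mid T_i,\tau_i,Y_i^{\tau_i})\Big)\\
&\overset{(b)}{=}\sum_i2^{-d}\sum_\tau\Inf(\Pi_i;Y_i^\tau\mid T_i)\\
&\overset{(c)}{\le}2^{-d}\sum_i\Ent(\Pi_i)\le\Lambda_0/2^d.
\end{align*}
For (a), we bound the first entropy by subadditivity and by dropping conditioning. For the second entropy, the messages are independent given $(\Theta,J)$, and the conditional law of $\Pi_i$ depends only on $(T_i,\tau_i,Y_i^{\tau_i})$.

Step (b) holds because, by (P2), $\tau_i$ is uniform and independent of the tree of player $i$. Step (c) holds because, again by (P2), the subtrees $Y_i^\tau$ are independent given $T_i$.

By Pinsker's inequality, the law of $(\Theta,\Pi,J)$ is within total variation distance $\sqrt{\Lambda_0/2^d}$ of the product of the laws of $(\Theta,\Pi)$ and $J$.

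We now build an $(r-1)$-round protocol for an instance $J\sim\mathcal D_{H-d}$. The players sample $(\Theta,\Pi)$ with public coins. Player $i$ uses its input as $Y_i^{\tau_i}$. It privately samples its other subtrees from their law conditioned on $(T_i,\tau_i,Y_i^{\tau_i},\Pi_i)$, choosing arbitrarily if this event has probability zero. The players then run rounds $2,\dots,r$ of the original protocol.

In the original process, conditioned on $(\Theta,\Pi,J)$, the other subtrees are independent across players and have exactly these laws. This is because each $\Pi_i$ constrains only the tree of player $i$. Hence the joint law of the output and the last permutation changes by at most $\sqrt{\Lambda_0/2^d}$ in total variation. The induction hypothesis completes the proof.
\end{proof}

{\bf The auction.} Let
\[ d=\lceil\log_2(\Lambda r^2m^5)\rceil,\qquad H=rd+1,\qquad k=\max\{k'\in\mathbb Z_{\ge0}:H^{6k'^2}\le m\},\qquad N=2k^3H^k. \]
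We will show that the approximation factor is at least $(k+1)/9$. This suffices, because $k+1>\sqrt{\log m/(6\log H)}$ and $\log H=O(\log(r\log(\Lambda m)))$. We may assume that $k\ge1$. Note that $k\le\log_2m<H$.

Take $k$ independent games drawn from $\mathcal D_H$, indexed by $c\in[k]$. The bidders are the tuples $\iota\in[N]^k$, and bidder $\iota$ knows the tree of player $\iota_c$ in game $c$ for each $c$. The items are the pairs $(h,a)\in[H]^k\times[N+1]^k$. The numbers of bidders and items are
\[ n_0=N^k\qquad\text{and}\qquad m_0=H^k(N+1)^k\le2H^kn_0. \]
Also $n_0\le m_0\le H^{k(k+5)}\le m$, since $N+1\le3k^3H^k\le H^{k+4}$. We pad the instance with worthless items and zero bidders, and ignore them from now on.

For $y\in[H]^k$, the \emph{punctured cube} at $y$ is $\{h\in[H]^k:h_c\ne y_c\text{ for all }c\}$. For $X\subseteq[H]^k$, let $g(X)$ be the least number of punctured cubes that cover $X$. The function $g$ is monotone and subadditive, and $g([H]^k)=k+1$ (Lemma~\ref{lem:cubes} in the appendix).

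Let $\sigma=(\sigma^1,\dots,\sigma^k)$ consist of one path in each tree of bidder $\iota$. For $h\in[H]^k$, let $a^\sigma(h)$ be the tuple whose entry $c$ is the element that $\sigma^c$ selects at layer $h_c$. We define
\[ v_\iota(S)=\max_\sigma\ g\big(\{h\in[H]^k:(h,a^\sigma(h))\in S\}\big). \]
This is a maximum of monotone subadditive functions, so it is monotone and subadditive.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
The secret paths of bidder $\iota$ give the items $(h,a)$ with $a_c=\pi^c_{h_c}(\iota_c)$ for all $c$. These bundles are disjoint for different bidders, and each has the maximum possible value $k+1$. Hence $\OPT=(k+1)n_0$ on every instance.

Let $(S_\iota)_\iota$ be the allocation found by the protocol, and let $s=2kH^k$. Call bidder $\iota$ \emph{lucky} if one of the following holds:
\begin{itemize}
\item[(i)] for some $c$, the bundle $S_\iota$ contains an item $(h,a)$ such that $a_c$ is the trap of layer $h_c$ in game $c$;
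\item[(ii)] $|S_\iota|>s$;
\item[(iii)] $|S_\iota|\le s$ and, for some $c$, the bundle contains an item with $h_c=H$ and $a_c=\pi^c_H(\iota_c)$.
\end{itemize}

We first show that a bidder who is not lucky has value at most $1$. Fix $\sigma$. If $\sigma^c$ is the secret path, let $y_c=H$. Otherwise, let $y_c$ be a layer in which $\sigma^c$ selects a trap, which exists by (P1). In both cases, $S_\iota$ contains no item $(h,a^\sigma(h))$ with $h_c=y_c$. So the set $\{h:(h,a^\sigma(h))\in S_\iota\}$ lies in the punctured cube at $y$, as needed.

Next, we count the lucky bidders. At most $km_0/(N+1)\le n_0/k^2$ items are of the kind described in (i), so at most $n_0/k^2$ bidders satisfy (i). At most $m_0/s\le n_0/k$ bidders satisfy (ii).

For (iii), fix $c$. The auction protocol yields a protocol for game $c$. The other games are sampled with public coins, and player $i$ simulates all bidders with $\iota_c=i$. The messages of a round have at most $\Lambda_0=m\Lambda$ bits in total. Let the output $\omega$ be the allocation. Let $\phi(\omega,\pi)$ be the fraction of bidders $\iota$ such that $|S_\iota|\le s$ and $S_\iota$ contains an item with $h_c=H$ and $a_c=\pi(\iota_c)$. For a fixed allocation, we have $\E_\pi\phi\le s/(N+1)\le1/k^2$. Lemma~\ref{lem:game} gives
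\[ \E\,\phi(\omega,\pi^c_H)\le\frac1{k^2}+r\sqrt{\frac{m\Lambda}{2^d}}\le\frac1{k^2}+\frac1{m^2}\le\frac2{k^2}. \]
Summing over $c$, the expected number of bidders that satisfy (iii) is at most $2n_0/k$.

In total, the expected number of lucky bidders is at most $4n_0/k$. The expected welfare is therefore at most $n_0+(k+1)\cdot4n_0/k\le9n_0$, which is $9\,\OPT/(k+1)$.
\end{proof}

\appendix

\section{Omitted proofs}

\begin{lemma}
\label{lem:proj}
Let $\vb$ be positive on $U_i$, and let $\va=\Proj_i(\vb)$. Then $\va$ is positive on $U_i$, and $D_i(\vo,\va)\le D_i(\vo,\vb)$ for every $\vo\in K_i$.
\end{lemma}
\begin{proof}
The function $D_i(\cdot,\vb)$ is continuous and strictly convex on the compact convex set $K_i$, so it has a unique minimizer. The set $K_i$ contains a point that is positive on all of $U_i$. If $a_u=0$ for some $u\in U_i$, the derivative from $\va$ toward that point would be $-\infty$, which contradicts optimality.

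First-order optimality now gives $\sum_{u\in U_i}c_u(o_u-a_u)\ln(a_u/b_u)\ge0$. Therefore
\[ D_i(\vo,\vb)-D_i(\vo,\va)=D_i(\va,\vb)+\sum_{u\in U_i}c_u(o_u-a_u)\ln\frac{a_u}{b_u}\ge0.\qedhere \]
\end{proof}

\begin{lemma}
\label{lem:cubes}
If $H\ge k+1$, the function $g$ of Section~\ref{sec:lb} is monotone and subadditive, and $g([H]^k)=k+1$.
\end{lemma}
\begin{proof}
A cover of a set also covers its subsets, and the union of two covers is a cover of the union. This gives the first two claims.

The $k$ coordinates of a point miss some value $b\in[k+1]$, and then the point lies in the punctured cube at $(b,\dots,b)$. Hence $k+1$ punctured cubes cover $[H]^k$. On the other hand, given $k$ punctured cubes at $y^1,\dots,y^k$, the point $(y^1_1,y^2_2,\dots,y^k_k)$ lies in none of them.
\end{proof}

\end{document}
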